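\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{From Gromov Hyperbolicity of the Kobayashi Metric\\ to Negatively Pinched K\"ahler Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
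\maketitle

\begin{abstract}
We prove that a bounded convex domain in $\C^n$ is Gromov hyperbolic for the Kobayashi distance if and only if it carries a complete K\"ahler metric with negatively pinched holomorphic bisectional curvature. The metric is induced by a proper holomorphic embedding into a finite-dimensional ball which multiplies Kobayashi distances by a constant, up to a bounded error. We construct such embeddings also for all smoothly bounded pseudoconvex domains of finite type in $\C^2$. This proves a conjecture of Bracci, Gaussier and Zimmer for convex domains, and its existence part in dimension two. By a second construction, smoothly bounded convex domains of type two carry complete K\"ahler metrics with negatively pinched real sectional curvature. That construction also characterizes the simply connected complex manifolds which admit a complete K\"ahler metric of negative sectional curvature.
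\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Domains of finite type are often described as negatively curved. Their Kobayashi metric has in general no curvature tensor, so this description is usually given the coarse meaning of Gromov hyperbolicity. Balogh and Bonk \cite{BB} established hyperbolicity for strongly pseudoconvex domains. Zimmer showed that it is equivalent to finite D'Angelo type for smoothly bounded convex domains \cite{Z16}, and later characterized it for all bounded convex domains \cite{Z22}. Fiacchi \cite{Fiacchi} treated finite type in $\C^2$, and Sarkar \cite{Sarkar} the $\C$-convex case. Lou, Qiao, Wang and Zhong \cite{LQWZ} proved that the local hyperbolicity constant at a convex boundary point is at most linear in the type. They deduced a negative bound for the asymptotic upper curvature, and pointed out that this is not a bound for the curvature of a K\"ahler metric.

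The question behind the present paper is whether the coarse negative curvature comes from an actual negatively curved K\"ahler metric. We call a curvature \emph{negatively pinched} if it lies between two negative constants. Yang \cite{Yang} proved that the bidisc has no complete K\"ahler metric with negatively pinched holomorphic bisectional curvature. Bracci, Gaussier and Zimmer \cite{BGZ} conjectured that a smoothly bounded pseudoconvex domain has a complete K\"ahler metric with negatively pinched bisectional curvature near the boundary exactly when it is of finite type. They proved the necessity of finite type for convex domains.

Less is known about existence. For strongly pseudoconvex domains it holds near the boundary by Klembeck \cite{Klembeck}, and globally by Bakkacha \cite{Bakkacha}. At weakly pseudoconvex points of smooth boundaries, the results we know concern special domains. Examples are Bland's theorem on Thullen domains \cite{Bland} and Gontard's nontangential estimates \cite{Gontard}.

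Our main result settles the question for bounded convex domains, with no boundary regularity. We write $K_\Omega$ and $k_\Omega$ for the Kobayashi distance and metric, and $\B^N$ for the unit ball of $\C^N$.

\begin{theorem}\label{thm:convex}
For a bounded convex domain $\Omega\subset\C^n$, the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $(\Omega,K_\Omega)$ is Gromov hyperbolic.
\item For every sufficiently small $\eps>0$ there are $N$, $C$ and a proper holomorphic embedding $F:\Omega\to\B^N$ such that, for all $x,y\in\Omega$,
\begin{equation}\label{eq:main}
\bigl|K_{\B^N}(F(x),F(y))-\eps K_\Omega(x,y)\bigr|\le C,
\qquad
C^{-1}k_\Omega\le F^*k_{\B^N}\le k_\Omega .
\end{equation}
\item $\Omega$ has a complete K\"ahler metric with negatively pinched holomorphic bisectional curvature.
\end{enumerate}
If $\partial\Omega$ is smooth, these conditions hold if and only if $\partial\Omega$ has finite D'Angelo type.
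\end{theorem}

The implication (c)$\Rightarrow$(a) is a combination of \cite{BGZ} and \cite{Z22}. The new content is that (a) implies (b), and hence (c). Bonk and Schramm \cite{BS} embedded geodesic Gromov hyperbolic spaces of bounded growth into real hyperbolic space by rough similarities. Statement (b) is a holomorphic version of their theorem. It exhibits every Gromov hyperbolic bounded convex domain as an undistorted complex submanifold of complex hyperbolic space.

In dimension two, finite type suffices without convexity.

\begin{theorem}\label{thm:C2}
Every smoothly bounded pseudoconvex domain of finite type in $\C^2$ satisfies \textup{(b)} and \textup{(c)}.
\end{theorem}

Some restriction is needed for (b) in higher dimensions, since Edigarian \cite{Edigarian} has found a pseudoconvex domain of finite type in $\C^3$ which is not Gromov hyperbolic.

Real sectional curvature need not decrease on complex submanifolds, so it requires another method. The earlier examples closest to ours have circular symmetry: Thullen domains \cite{Bland}, certain disc bundles \cite{HCW}, and Seshadri's unpinched metric on $\C^n$ \cite{Seshadri}. We show that no symmetry is needed.

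\begin{theorem}\label{thm:pinched}
Let $\Omega=\{\rho<0\}$ be a relatively compact domain in a complex manifold, where $\rho$ is smooth and strictly plurisubharmonic near $\overline\Omega$. Suppose that the only critical point of $\rho$ in $\overline\Omega$ is a nondegenerate minimum. Then $\Omega$ has a complete K\"ahler metric with negatively pinched real sectional curvature. In particular, this holds for every smoothly bounded convex domain of type two.
\end{theorem}

\begin{theorem}\label{thm:hadamard}
For a simply connected complex manifold $X$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $X$ has a complete K\"ahler metric of nonpositive sectional curvature.
\item $X$ has a smooth strictly plurisubharmonic exhaustion whose only critical point is a nondegenerate minimum.
\item $X$ has a complete K\"ahler metric of negative sectional curvature.
\end{enumerate}
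\end{theorem}

The implication (i)$\Rightarrow$(ii) is Wu's classical observation; see \cite{GW}. Every convex domain, including the polydisc, has a smooth strongly convex exhaustion and therefore satisfies (iii). Thus the pinching in Theorem~\ref{thm:convex} cannot be dropped. We do not know whether bisectional curvature can be replaced there by sectional curvature.

Several ideas in the construction of $F$ have earlier sources. We add localized holomorphic maps orthogonally to the current image, as in the embeddings of strongly pseudoconvex domains by L{\o}w \cite{Low} and Forstneri\v c \cite{Forstneric}; see \cite{NS} for proper maps from weakly pseudoconvex domains. Nets on widely separated scales go back to Assouad \cite{Assouad}, and are combined with orthogonal corrections in \cite{Tao}. A similar greedy subtraction of localized functions appears in \cite{CM}. What we need in addition is the exact rate $1-|F|^2\asymp e^{-2\eps K_\Omega(o,\cdot)}$, with matching lower bounds for the differential and the increments of $F$.

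\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:coords} constructs holomorphic maps localized at an arbitrary point and scale. Section~\ref{sec:embedding} assembles them into the embedding and proves Theorems~\ref{thm:convex} and~\ref{thm:C2}. Section~\ref{sec:sectional}, which can be read independently, proves Theorems~\ref{thm:pinched} and~\ref{thm:hadamard}. Section~\ref{sec:appl} gives two applications of the embedding.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The letters $c,C$ denote positive constants which may change from line to line and do not depend on the points or vectors involved. We write $A\asymp B$ if $cB\le A\le CB$. Smooth means $C^\infty$.

Outside Section~\ref{sec:sectional}, $\Omega\subset\C^n$ is a bounded domain on which $K=K_\Omega$ is complete, as it is for every bounded convex domain. Then $(\Omega,K)$ is proper and geodesic. We put $k=k_\Omega$, write $B_K(z,r)$ for Kobayashi balls, and let $\delta(z)$ be the Euclidean distance to $\partial\Omega$.

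\subsection{The Kobayashi metric}

We normalize by $k_\D(0;1)=1$. Then $k_{\B^N}$ is the K\"ahler metric with potential $-\log(1-|w|^2)$. Its bisectional curvature lies in $[-4,-2]$, and
\begin{equation}\label{eq:ball}
k_{\B^N}(w;v)^2\ge\frac{|v|^2}{1-|w|^2},\qquad
\cosh K_{\B^N}(w,w')=\frac{|1-\langle w,w'\rangle|}{\sqrt{(1-|w|^2)(1-|w'|^2)}}.
\end{equation}
The function $|1-\langle w,w'\rangle|^{1/2}$ satisfies the triangle inequality on the ball \cite[Proposition~5.1.2]{Rudin}.

For a $C^1$ map $u$ from $\Omega$ to a Euclidean space, put
\[
|\dd u|_k(z)=\sup_{v\ne0}\frac{|\dd u_z(v)|}{k(z;v)}.
\]
Since $K$ is the integrated form of $k$, the increment of $u$ along a geodesic is at most the integral of any continuous majorant of $|\dd u|_k$. If $u$ is holomorphic, Cauchy's estimate on analytic discs gives
\begin{equation}\label{eq:cauchy}
|\dd u|_k(z)\le C_r\sup_{B_K(z,r)}|u|.
\end{equation}

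\begin{lemma}\label{lem:chart}
Let $\Phi:\B^n\to\Omega$ and $\chi:\Omega\to\C^l$ be holomorphic, with $|\chi|\le A$ and $|\dd(\chi\circ\Phi)_0(v)|\ge|v|/A$. There are $r,c>0$, depending only on $A$ and $n$, such that $B_K(\Phi(0),r)\subset\Phi(\frac12\B^n)$ and $|\dd\chi_z(v)|\ge ck(z;v)$ on $B_K(\Phi(0),r)$.
\end{lemma}

\begin{proof}
Cauchy's estimates give $r_0\in(0,\frac12)$ such that $|\dd(\chi\circ\Phi)_\zeta(v)|\ge|v|/(2A)$ for $|\zeta|\le r_0$. As $|\dd\chi|_k\le A$, for these $\zeta$ we have
\[
|v|/(2A^2)\le k(\Phi(\zeta);\dd\Phi_\zeta(v))\le2|v|.
\]
So $\Phi$ is locally biholomorphic there, and every path from $\Phi(0)$ of length less than $r_0/(2A^2)$ lifts to $r_0\B^n$. Both assertions follow.
\end{proof}

\subsection{Gromov hyperbolicity}

Let $(x\mid y)_a=\frac12(K(a,x)+K(a,y)-K(x,y))$. Fix $o\in\Omega$ and put
\[
h(z)=K(o,z),\qquad \sigma_a(z)=(o\mid z)_a=h(a)-(a\mid z)_o .
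\]
The function $\sigma_a$ is $1$-Lipschitz, and
\begin{equation}\label{eq:sigma}
(h(a)-h(z))_+\le\sigma_a(z)\le K(a,[o,z])\le h(a)
\end{equation}
for every geodesic $[o,z]$. If a geodesic $\gamma$ from $x$ to $y$ is parametrized on $[-(o\mid y)_x,(o\mid x)_y]$, the triangle inequality gives
\begin{equation}\label{eq:geod}
h(\gamma(t))\ge(x\mid y)_o+|t|.
\end{equation}

Gromov hyperbolicity means that, for some $\Delta\ge0$ and all $a,x,y,z$,
\[
(x\mid y)_a\ge\min\{(x\mid z)_a,(z\mid y)_a\}-\Delta .
\]
We use two standard consequences \cite[Chapter~III.H]{BH}. First, the point $\gamma(0)$ above is at bounded distance from the point of $[o,x]$ where $h=(x\mid y)_o$. Second, if $\gamma$ is any quasi-geodesic from $o$ to $z$, then
\begin{equation}\label{eq:morse}
|\sigma_a(z)-K(a,\gamma)|\le C,
\end{equation}
where $C$ depends only on $\Delta$ and the quasi-geodesic constants.

\subsection{Affine limits}

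Let $\Omega$ be bounded and convex. Let $\mathcal O(\Omega)$ be the set of convex domains containing no complex line which are local Hausdorff limits $D=\lim A_j\Omega$, where the $A_j$ are complex affine automorphisms. Such a $D$ is an \emph{affine limit} if the $A_j$ can be chosen so that $A_j^{-1}w$ leaves every compact subset of $\Omega$ for some $w\in D$.

\begin{theorem}[{\cite[Theorem~1.5]{Z22}}]\label{thm:Z}
$(\Omega,K)$ is Gromov hyperbolic if and only if no domain in $\mathcal O(\Omega)$ has a nonconstant analytic disc in its boundary.
\end{theorem}

\begin{theorem}[{\cite[Theorems~1.2 and~2.3]{BGZ}}]\label{thm:BGZ}
If $\Omega$ has a complete K\"ahler metric with negatively pinched bisectional curvature, then neither $\Omega$ nor any of its affine limits has a nonconstant analytic disc in its boundary.
\end{theorem}

\section{Localized holomorphic coordinates}\label{sec:coords}

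The set $\{\sigma_a\le1\}$ is the shadow of $a$ as seen from $o$. Our building blocks are nondegenerate on this shadow and decay rapidly away from it.

\begin{definition}\label{def:loc}
The domain $\Omega$ has \emph{localized coordinates} if for every $s>0$ there are $\alpha\in(0,1]$ and holomorphic maps $\Phi_a:\B^n\to\Omega$ and $\psi_a:\Omega\to\C^{n+1}$, $a\in\Omega$, such that $\psi_o$ is injective and the following hold with constants independent of $a$.
\begin{enumerate}[label=(L\arabic*)]
\item $\Phi_a(0)=a$ and $k(a;\dd(\Phi_a)_0(v))\ge c|v|$.
\item $|\psi_a|\le Ce^{-s\sigma_a}$ and $|\dd\psi_a|_k\le Ce^{-s\sigma_a-\alpha K(a,\cdot)}$ on $\Omega$.
\item If $\sigma_a(z)\le1$, then $|\psi_a(z)|\ge c$. If also $K(a,z)\le R$, then $|\dd(\psi_a)_z(v)|\ge c_Rk(z;v)$, where $c_R>0$ for every $R$.
\end{enumerate}
\end{definition}

\subsection{Convex domains}

\begin{proposition}\label{prop:convex}
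Every Gromov hyperbolic bounded convex domain has localized coordinates.
\end{proposition}

Let $\Omega$ be such a domain, with $o=0$. Let $\cL$ be the compact set of complex affine functions $\ell$ with $\ell(0)=1$ and $\Re\ell>0$ on $\Omega$. Denoting linear parts by a prime, define
\[
\varrho(z)=\min_{\ell\in\cL}\Re\ell(z),\qquad
\|v\|_z=\max_{\ell\in\cL}\frac{|\ell'(v)|}{\Re\ell(z)}.
\]
Then $0<\varrho\le1$ on $\Omega$ and $\varrho=0$ on $\partial\Omega$. The disc $z+r\D v$ lies in $\Omega$ exactly when $r\|v\|_z\le1$. Comparison with these discs and with half-planes gives the standard bounds $\frac12\|v\|_z\le k(z;v)\le\|v\|_z$.

Since $|\Re\ell(w)/\Re\ell(z)-1|\le\|w-z\|_z$, we have
\begin{equation}\label{eq:c1}
\varrho(w)\le(1+\|w-z\|_z)\varrho(z),\qquad
\|w-z\|_z\le\tfrac12\ \Longrightarrow\ K(z,w)\le1.
\end{equation}
The Schwarz lemma for the functions $\ell$ gives, with $E=e^{2K(z,w)}$,
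\begin{equation}\label{eq:c2}
\varrho(w)\le E\varrho(z),\qquad \|v\|_w\le E\|v\|_z,\qquad \|w-z\|_z\le E.
\end{equation}
For $z\in\overline\Omega$ and $t\in[0,1]$, put $z^t=(1-t)z$. Then $\varrho(z^t)=t+(1-t)\varrho(z)\asymp t+\varrho(z)$. As $\|v\|_w\le C|v|/\varrho(w)$, we get
\begin{equation}\label{eq:c3}
\|z\|_{z^t}\le\frac C{t+\varrho(z)},\qquad
K(z^{t'},z^t)\le C\log\frac{t+\varrho(z)}{t'+\varrho(z)}\quad(t'\le t).
\end{equation}
By \eqref{eq:c2} and \eqref{eq:c3}, the radial segments, parametrized by $\log(t+\varrho(z))$, are quasi-geodesics with uniform constants.

We use a version of Frankel's affine normalization \cite{Frankel}. Given $a\in\Omega$, choose $\lambda_1,\dots,\lambda_n$ among the forms $\ell'/\Re\ell(a)$, $\ell\in\cL$, with determinant of maximal modulus. By Cramer's rule, every other such form is a combination of the $\lambda_i$ with coefficients of modulus at most one. Thus $L_a(z)=(\lambda_i(z-a))_{i\le n}$ satisfies
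\begin{equation}\label{eq:c4}
n^{-1/2}\|v\|_a\le|L_a'v|\le n^{1/2}\|v\|_a,\qquad
n^{-1/2}\B^n\subset L_a\Omega\subset\{\Re\zeta_i>-1\text{ for all }i\}.
\end{equation}

The next lemma is an expansion property of the kind studied in \cite{WZ}.

\begin{lemma}\label{lem:expand}
There is $\beta\in(0,1]$ such that $\|v\|_{z^t}\le C(\varrho(z)/t)^\beta\|v\|_z$ whenever $z\in\Omega$ and $\varrho(z)\le t\le1$.
\end{lemma}

\begin{proof}
We claim that for some $A>1$ we have $\|v\|_{\xi^t}\le\frac12\|v\|_{\xi^{t/A}}$ for all $\xi\in\partial\Omega$, $t\in(0,1]$ and $v$. Otherwise there are $\xi_j,t_j,v_j$ such that the points $a_j=\xi_j^{t_j}$ and $b_j=\xi_j^{t_j/j}$ satisfy $\|v_j\|_{a_j}=1$ and $\|v_j\|_{b_j}<2$. By \eqref{eq:c3},
\[
\|\xi_j-a_j\|_{a_j}\le C,\qquad \|\xi_j-b_j\|_{a_j}\le C/j.
\]
By \eqref{eq:c4}, we can pass to a subsequence along which $L_{a_j}\Omega\to D\in\mathcal O(\Omega)$, the points $L_{a_j}\xi_j$ and $L_{a_j}b_j$ tend to one point $\zeta\in\partial D$, and $L_{a_j}'v_j\to v\ne0$. Then $\zeta+\frac12\D v\subset\overline D$. The center of this disc is in $\partial D$, so by convexity the whole disc is. This contradicts Theorem~\ref{thm:Z}.

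Iterate the claim, and use \eqref{eq:c2} and \eqref{eq:c3} for a last step of ratio at most $A$. This gives $\|v\|_{\xi^t}\le C(t'/t)^\beta\|v\|_{\xi^{t'}}$ for $0<t'\le t$. Finally, every $z\in\Omega$ has the form $\xi^{\varrho(z)}$, and then $z^t=\xi^{\varrho(z^t)}$ with $\varrho(z^t)\ge t$.
\end{proof}

\begin{lemma}\label{lem:Lambda}
There is $\alpha\in(0,1]$ such that, for $a,z\in\Omega$ and $\Lambda=2+\|z-a\|_a$,
\[
\sigma_a(z)\le C\log\Lambda,\qquad
\|v\|_a\le\Lambda^Ce^{-\alpha K(a,z)}\|v\|_z.
\]
Moreover, $\Lambda\le C$ if $\sigma_a(z)\le1$.
\end{lemma}

\begin{proof}
Put $t=\min\{1,C_1\Lambda^{1/\beta}\varrho(a)\}$, with $C_1$ a large constant. By \eqref{eq:c1}, $t\ge\max\{\varrho(a),\varrho(z)\}$. We have $\|z^t-a^t\|_{a^t}\le\frac12$: this is trivial if $t=1$, and follows from Lemma~\ref{lem:expand} otherwise. Hence $K(a,z^t)\le C\log\Lambda$ by \eqref{eq:c1} and \eqref{eq:c3}. Since $z^t$ lies on the radial segment from $o$ to $z$, the first estimate follows from \eqref{eq:morse}.

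Next, \eqref{eq:c2}, Lemma~\ref{lem:expand} and \eqref{eq:c3} give
\[
\|v\|_a\le\Lambda^C(\varrho(z)/t)^\beta\|v\|_z,\qquad
K(a,z)\le C\log\Lambda+C_2\log(t/\varrho(z)),
\]
with $C_2\ge1$. This proves the second estimate with $\alpha=\beta/C_2$.

If $\sigma_a(z)\le1$, then \eqref{eq:morse} gives $t'\in[0,1]$ with $K(a,z^{t'})\le C$. By \eqref{eq:c2} and \eqref{eq:c3},
\[
\|z-a\|_a\le\|z^{t'}-a\|_a+C\|t'z\|_{z^{t'}}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
The maps $\Phi_a(\zeta)=L_a^{-1}(\zeta/\sqrt n)$ satisfy (L1). For a positive integer $p$, set
\[
\Theta(\zeta)=\prod_{i=1}^n(2+\zeta_i)^{-p}\cdot(1,\zeta),\qquad \psi_a=\Theta\circ L_a .
\]
If $\Re\zeta_i\ge-1$, then $|2+\zeta_i|\ge\max\{1,|\zeta_i|\}$. Therefore
\[
|\psi_a(z)|\le C_p\Lambda^{1-p},\qquad |\dd(\psi_a)_z(v)|\le C_p\Lambda^{1-p}\|v\|_a.
\]
Lemma~\ref{lem:Lambda} gives (L2) once $p$ is large in terms of $s$.

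On $\{\Re\zeta_i\ge-1\text{ for all }i\}$ the map $\Theta$ is a nowhere vanishing injective immersion. If $\sigma_a(z)\le1$, then $L_az$ lies in a fixed compact part of this set. So $|\psi_a(z)|\ge c$ and $|\dd(\psi_a)_z(v)|\ge c\|v\|_a\ge ce^{-2K(a,z)}k(z;v)$, which is (L3).
\end{proof}

\subsection{Finite type in dimension two}

\begin{proposition}\label{prop:C2}
Every smoothly bounded pseudoconvex domain of finite type in $\C^2$ has localized coordinates.
\end{proposition}

Let $r$ be a defining function of $\Omega$, let $m$ bound the type, and let $B$ be the Bergman kernel. We recall Catlin's description of the boundary \cite[Section~1 and Theorems~1,~2]{Catlin}. After a unitary change of coordinates, each boundary point has a neighborhood $U$ on which $\partial r/\partial\Re z_2\ge c$. For $z\in U$ there are radii $\tau(z,t)$ and polynomial automorphisms
\[
\Psi_z(\zeta)=\Bigl(z_1+\zeta_1,\ z_2+d_0\zeta_2+\sum_{l=1}^md_l\zeta_1^l\Bigr),
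\]
with bounded coefficients and $|d_0|\asymp1$, such that the linear part of $r\circ\Psi_z$ at $0$ is $\Re\zeta_2$. Put $Q_t(z)=\Psi_z(\{|\zeta_1|<\tau(z,t),\,|\zeta_2|<t\})$. The following hold for points of $U$ and bounded $t$.
\begin{enumerate}[label=(C\arabic*)]
\item $\tau(z,t)\le Ct^{1/m}$, and $\lambda^{1/m}\le\tau(z,\lambda t)/\tau(z,t)\le\lambda^{1/2}$ for $\lambda\ge1$.
\item If $w\in Q_t(z)$, then $|r(w)-r(z)|\le Ct$ and $\tau(w,t)\asymp\tau(z,t)$.
\item The Kobayashi and Carath\'eodory metrics at $z\in\Omega$ are both comparable to
\[
\frac{|\partial r_z(v)|}{\delta(z)}+\frac{|v_1|}{\tau(z,\delta(z))}.
\]
\item For $z,w\in\Omega$, we have $B(z,z)\asymp\delta(z)^{-2}\tau(z,\delta(z))^{-2}$ and $|B(w,z)|\le Ct^{-2}\tau(z,t)^{-2}$, where $t=\delta(z)+\delta(w)+\inf\{t':w\in Q_{t'}(z)\}$.
\end{enumerate}
The off-diagonal estimate in (C4) is due to McNeal \cite{McNeal} and Nagel, Rosay, Stein and Wainger \cite{NRSW}. The use of Bergman kernels to build peaking functions goes back to Forn{\ae}ss and McNeal \cite{FM}.

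By (C3), throughout $\Omega$,
\begin{equation}\label{eq:f1}
\delta(w)\le Ce^{CK(z,w)}\delta(z),\qquad |v|\le C\delta(z)^{1/m}k(z;v).
\end{equation}
In particular $K$ is complete. It is Gromov hyperbolic by \cite[Theorem~1.1]{Fiacchi}.

Choose $U_1\Subset U_2\Subset U_3\Subset U$, and cover $\partial\Omega$ by finitely many such sets $U_1$. In this subsection $z^t=z-(0,t)$. There is $t_0>0$ such that $z^t\in\Omega\cap U$ and $\delta(z^t)\asymp\delta(z)+t$ for $z\in\Omega\cap U_3$ and $0\le t\le t_0$. Since $k(z;v)\le|v|/\delta(z)$, we have $K(z,z^t)\le C\log(1+t/\delta(z))$, and hence $\delta\le Ce^{-ch}$. By \eqref{eq:f1}, these segments, followed by paths of bounded length to $o$, are uniform quasi-geodesics. Thus
\begin{equation}\label{eq:f2}
\Bigl|\sigma_a(z)-\min_{0\le t\le t_0}K(a,z^t)\Bigr|\le C,\qquad a\in\Omega,\ z\in\Omega\cap U_3 .
\end{equation}
Let $w=z^t$ attain this minimum. Then $\delta(z)\le Ce^{-cK(z,w)}\delta(w)$ and $\delta(w)\le Ce^{CK(a,w)}\delta(a)$, so
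\begin{equation}\label{eq:f3}
\delta(z)\le C\delta(a)\,e^{C\sigma_a(z)-cK(a,z)}.
\end{equation}
This holds for all $a,z\in\Omega$. Indeed, for $z$ in a compact set it follows from \eqref{eq:f1}, because then $\sigma_a(z)\ge K(a,z)-C$.

\begin{lemma}\label{lem:translate}
Let $z,b,w\in\Omega\cap U_3$ and $0\le t\le t_0$. Put $\lambda=\delta(z)/(\delta(z)+t)$ and $f_b=B(\cdot,b)/B(b,b)$. Then
\[
c\lambda k(z;v)\le k(z^t;v)\le C\lambda^{1/m}k(z;v),\qquad
|f_b(w)|\le Ce^{-c\sigma_b(w)}.
\]
\end{lemma}

\begin{proof}
Put $t'=\delta(z)+t$. Since $z^t\in Q_{Ct'}(z)$, we have $\tau(z^t,\delta(z^t))\asymp\tau(z,t')$. Also $|\partial r_{z^t}(v)-\partial r_z(v)|\le Ct'|v|$, while $|v|\le C(|v_1|+|\partial r_x(v)|)$ at every $x\in U$. Hence (C3) gives
\[
k(z^t;v)\asymp|\partial r_z(v)|/t'+|v_1|/\tau(z,t'),
\]
and the first assertion follows from (C1).

Now let $t$ be the number attached to $(b,w)$ in (C4), so that $|f_b(w)|\le C(\delta(b)/t)^2$. It suffices to show that $\sigma_b(w)\le C+C\log(t/\delta(b))$. If $t$ exceeds a small fixed constant, this follows from $\sigma_b\le h(b)$. Otherwise $r\le Ct$ on $Q_{4t}(b)$, so the translate of $Q_{4t}(b)$ by $(0,-At)$ lies in $\Omega$ for a fixed large $A$. This translate is biholomorphic to a bidisc with center $b^{At}$. As $w\in Q_{2t}(b)$, (C1) gives $K(b^{At},w^{At})\le C$. Now apply \eqref{eq:f2}.
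\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C2}]
For $a$ in any fixed compact set containing $o$, we can take small Euclidean balls as charts and $\psi_a(z)=(1,z)$, by \eqref{eq:f1}. So let $a\in\Omega\cap U_1$ with $\delta(a)$ small. For $b\in\Omega\cap U_3$, the map
\[
\Phi_b(\zeta)=\Psi_b\bigl(\tau(b,c\delta(b))\zeta_1,\ c\delta(b)\zeta_2\bigr)
\]
satisfies (L1), by (C1)--(C3).

\emph{Step 1: a local map.} Among the holomorphic functions $\Omega\to\D$ vanishing at $b$, choose two whose differentials at $b$ have determinant of maximal modulus. By Cramer's rule and (C3), they form a map $\chi_b:\Omega\to\D^2$ with $|\dd(\chi_b)_b(v)|\ge ck(b;v)$. By Lemmas~\ref{lem:chart} and~\ref{lem:translate} and by \eqref{eq:cauchy}, there is $r_1>0$ such that, for $b\in\Omega\cap U_2$,
\begin{equation}\label{eq:f4}
|f_b|\ge\tfrac12\quad\text{and}\quad|\dd\chi_b(v)|\ge ck(\cdot\,;v)\qquad\text{on }B_K(b,r_1).
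\end{equation}
Let $M$ be a large constant and $p$ a large integer. Put $t=M\delta(a)$, $b=a^t$, and
\[
\varphi_a(z)=f_b(z^t)^p\,\bigl(1,\chi_b(z^t)\bigr),\qquad z\in\Omega\cap U_2 .
\]

Suppose that $\sigma_a(z)\le1$, and let $\gamma$ be a geodesic from $a=\gamma(0)$ to $z$. The triangle inequality gives $\sigma_a\le1$ along $\gamma$. So $\delta(\gamma(u))\le C\delta(a)e^{-cu}$ by \eqref{eq:f3}. By \eqref{eq:f1}, $\gamma$ has Euclidean length at most $C\delta(a)^{1/m}$. By Lemma~\ref{lem:translate}, its translate has Kobayashi length at most $CM^{-1/m}$. We fix $M$ so that this is less than $r_1$. Then $z^t\in B_K(b,r_1)$. Since $\chi_b(z^t)$ consists of quotients of components of $\varphi_a$, \eqref{eq:f4} yields
\begin{equation}\label{eq:f5}
|\varphi_a(z)|\ge c,\qquad|\dd(\varphi_a)_z(v)|\ge ck(z^t;v)\qquad\text{if }\sigma_a(z)\le1.
\end{equation}

For all $z\in\Omega\cap U_2$, \eqref{eq:f2} and $K(a,b)\le C$ give $\sigma_a(z)\le\sigma_b(z^t)+C$. Hence Lemma~\ref{lem:translate} and \eqref{eq:cauchy} give, with $c$ independent of $p$,
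\[
|\varphi_a(z)|\le C_pe^{-cp\sigma_a(z)},\qquad
|\dd\varphi_a|_k(z)\le C_pe^{-cp\sigma_a(z)}\bigl(\delta(z)/\delta(a)\bigr)^{1/m}.
\]
By \eqref{eq:f3}, $\varphi_a$ satisfies (L2) on $\Omega\cap U_2$ when $p$ is large.

\emph{Step 2: globalization.} Take $\vartheta\in C_c^\infty(U_2)$ equal to one near $\overline{U_1}$. The support of $\dd\vartheta$ is at a definite Euclidean distance from $a$. So, by (C1) and (C4), $\varphi_a$ is holomorphic and $O(\delta(a)^{2p})$ on Euclidean balls of radius $c\delta(a)$ about the points of $\overline\Omega\cap\operatorname{supp}\dd\vartheta$. Thus $\varphi_a\bar\partial\vartheta$ is $O(\delta(a)^{2p-4})$ in $C^4(\overline\Omega)$.

By Kohn \cite{Kohn}, the $\bar\partial$-equation on a smoothly bounded pseudoconvex domain is solvable with estimates in each Sobolev space $H^l$. As $H^4\subset C^1$ in real dimension four, there is $E_a$ with
\[
\bar\partial E_a=\varphi_a\bar\partial\vartheta,\qquad \|E_a\|_{C^1(\overline\Omega)}\le C\delta(a)^{2p-4}.
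\]
The map $\psi_a=\vartheta\varphi_a-E_a$ is holomorphic on $\Omega$. By \eqref{eq:f1},
\[
|\dd E_a|_k+|\varphi_a|\,|\dd\vartheta|_k\le C\delta(a)^{2p-4}\delta^{1/m}.
\]
Since $\delta\le Ce^{-ch}$, $\sigma_a\le h(a)$ and $K(a,z)\le h(a)+h(z)$, condition (L2) holds for $p$ large and $\alpha$ small.

Finally, let $\delta(a)$ be small enough. Then $\vartheta=1$ near $\{\sigma_a\le1\}$. Because $|v|\le Ck(z^t;v)$, the bounds \eqref{eq:f5} persist for $\psi_a$. Lemma~\ref{lem:translate} and \eqref{eq:f1} now give (L3).
\end{proof}

\section{Embedding into the ball and bisectional curvature}\label{sec:embedding}

\begin{theorem}\label{thm:embed}
If $\Omega$ is Gromov hyperbolic and has localized coordinates, then it satisfies conditions \textup{(b)} and \textup{(c)} of Theorem~\ref{thm:convex}.
\end{theorem}

We assume these two hypotheses until the theorem is proved.

\subsection{Nets and parameters}

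\begin{lemma}\label{lem:growth}
There is $D$ such that a Kobayashi ball of radius $R$ contains at most $Ce^{DR}$ points with mutual distances at least one.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:chart} to $\Phi_a$ and $\psi_a$, with $s=1$. The maps $\Phi_a$ are uniformly Lipschitz on $\frac12\B^n$. So there are $r\in(0,\frac12)$ and $P$ such that every ball of radius $2r$ is covered by $P$ balls of radius $r$. As the space is geodesic, induction shows that a ball of radius $(j+1)r$ is covered by $P^j$ balls of radius $r$. Each of these contains at most one of the points.
\end{proof}

Fix the maps $\psi_a$ and the exponent $\alpha$ corresponding to $s=2D+3$. The construction has two large parameters $\Gamma\ge T\ge1$. Until they are fixed, $c$ and $C$ are independent of $T$, $\Gamma$ and the target dimension $N$. The constants $c_T,C_T$ may depend on $T$, but not on $\Gamma$ or $N$.

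For $j\ge0$, let $\cN_j$ be a maximal $1$-separated subset of $\{h=jT\}$. Then $\cN_0=\{o\}$, each $\cN_j$ is finite, and $\cN=\bigcup_j\cN_j$ is $1$-separated. For $a,b\in\cN_j$ and $z\in\Omega$, hyperbolicity gives
\begin{equation}\label{eq:pairs}
K(a,b)=2jT-2(a\mid b)_o\le2\max\{\sigma_a(z),\sigma_b(z)\}+2\Delta.
\end{equation}
So at most $Ce^{2DR}$ points $a\in\cN_j$ have $\sigma_a(z)\le R$. With $w_a=e^{-(2D+1)\sigma_a}$, it follows that
\begin{equation}\label{eq:weights}
\sum_{a\in\cN_j}w_a\le C,\qquad
|\psi_a|\le Cw_ae^{-2\sigma_a},\qquad
|\dd\psi_a|_k\le Cw_ae^{-2\sigma_a-\alpha K(a,\cdot)}.
\end{equation}

Multiply all $\psi_a$ by one small constant, independent of $T$, so that
\[
S_j:=\sum_{a\in\cN_j}|\psi_a|^2\le1\quad\text{on }\Omega.
\]
Choose $\mu\in(0,1]$ with $|\psi_a|^2\ge\mu$ on $\{\sigma_a\le1\}$. If $h(z)\ge jT$, some $a\in\cN_j$ is within distance one of the point of $[o,z]$ where $h=jT$. Then $\sigma_a(z)\le1$ by \eqref{eq:sigma}. Hence $S_j\ge\mu$ on $\{h\ge jT\}$. Define $\theta$ and $\eps$ by
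\[
\theta=(1+\mu/4)^{-1}=e^{-2\eps T}.
\]
Thus $\theta\in[\frac45,1)$ is independent of $T$, and every small $\eps$ corresponds to a large $T$. We take $T$ so large that $\theta^{-1}e^{-\alpha T}\le\frac12$ and $\eps\le\alpha/4$.

\subsection{Construction of the map}

We construct, by induction on $j$, maps
\[
G_j=\sum_{a\in\cN_j}t_aV_a\psi_a,\qquad F_j=\sum_{i<j}G_i,\qquad F_0=0,
\]
where $t_a>0$ and $V_a:\C^{n+1}\to\C^N$ is a linear isometry. Put
\[
u_j=1-|F_j|^2,\qquad y_j=2\theta^{-j}u_j-1.
\]
The inductive assertion is
\begin{equation}\label{eq:induction}
y_j\ge\mu/8\ \text{ on }\Omega,\qquad y_j\le1\ \text{ on }\{h\ge jT\}.
\end{equation}
It holds for $j=0$, as $y_0=1$. Given \eqref{eq:induction}, define $t_a$ for $a\in\cN_j$ by $t_a^2=\frac12\theta^jy_j(a)$. Then
\begin{equation}\label{eq:coeff}
ce^{-\eps h(a)}\le t_a\le\theta^{j/2}=e^{-\eps h(a)}.
\end{equation}
Choose the $V_a$, $a\in\cN_j$, one at a time. We require the range of $V_a$ to be orthogonal to the vector $F_j(a)$, and to the range of every previously chosen $V_b$ with $K(a,b)\le\Gamma$ or $b=o$. By Lemma~\ref{lem:growth}, this is possible in a dimension $N$ which depends on $\Gamma$ but not on $j$.

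\begin{lemma}\label{lem:induction}
If $T$ is large, then \eqref{eq:induction} holds for all $j$. The series $F=\sum_jG_j$ converges uniformly, and
\begin{equation}\label{eq:rate}
1-|F|^2\asymp e^{-2\eps h}.
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{eq:induction} up to the index $j$. From \eqref{eq:sigma}, \eqref{eq:weights} and \eqref{eq:coeff} we get, for $i\le j$,
\begin{equation}\label{eq:G}
|G_i|\le C\theta^{i/2}e^{-(iT-h)_+},\qquad
|\dd G_i|_k\le C\theta^{i/2}e^{-\alpha|h-iT|}.
\end{equation}
Summing a geometric series gives
\[
|\dd F_i|_k\le C\sum_{l<i}\theta^{l/2}e^{\alpha(lT-h)}\le C\theta^{i/2}e^{-\alpha T}e^{\alpha(iT-h)}.
\]
By \eqref{eq:geod}, the integral of $e^{\alpha(iT-h)}$ along a geodesic from $a\in\cN_i$ to $z$ is at most $2\alpha^{-1}e^{\alpha\sigma_a(z)}$. Therefore
\begin{equation}\label{eq:slowF}
|F_i-F_i(a)|\le C\theta^{i/2}e^{-\alpha T}e^{\sigma_a},\qquad a\in\cN_i .
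\end{equation}
By the choice of $V_a$,
\[
X_i:=\langle G_i,F_i\rangle=\sum_{a\in\cN_i}t_a\langle V_a\psi_a,F_i-F_i(a)\rangle .
\]
Inserting \eqref{eq:weights}, \eqref{eq:slowF} and the bound for $\dd F_i$, we obtain
\begin{equation}\label{eq:X}
|X_i|\le C\theta^ie^{-\alpha T}e^{-(iT-h)_+},\qquad
|\dd X_i|_k\le C\theta^ie^{\alpha(iT-h)}.
\end{equation}

We have $u_{i+1}=u_i-|G_i|^2-2\Re X_i$. Summing \eqref{eq:G} and \eqref{eq:X} over $i<j$ gives $|\dd u_j|_k\le C\theta^je^{-\alpha T}e^{\alpha(jT-h)}$. Integrating as before,
\[
|y_j-y_j(a)|\le Ce^{-\alpha T}e^{\sigma_a},\qquad a\in\cN_j .
\]
In the expansion of $|G_j|^2$, a pair $a\ne b$ contributes only if $K(a,b)>\Gamma$. For such a pair, \eqref{eq:pairs} and \eqref{eq:weights} give $|\psi_a||\psi_b|\le Cw_aw_be^{-\Gamma}$. Consequently, uniformly on $\Omega$,
\[
2\theta^{-j}|G_j|^2=\sum_{a\in\cN_j}y_j(a)|\psi_a|^2+O(e^{-\Gamma})=S_jy_j+O(e^{-\alpha T}).
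\]
Since $\theta^{-1}-1=\mu/4$, the recursion for $u_j$ becomes
\[
y_{j+1}=\theta^{-1}(1-S_j)y_j+\mu/4+O(e^{-\alpha T}).
\]
The implied constant is independent of $j$. Take $T$ so large that the error is at most $\mu/8$. Then $y_{j+1}\ge\mu/8$ on $\Omega$, while on $\{h\ge jT\}$
\[
y_{j+1}\le(1+\mu/4)(1-\mu)+3\mu/8\le1.
\]
This closes the induction. Uniform convergence follows from \eqref{eq:G}.

By \eqref{eq:G} and \eqref{eq:X}, $|u_{i+1}-u_i|\le C\theta^ie^{-(iT-h)_+}$ for all $i$. At a point with $jT\le h<(j+1)T$, it follows that $1-|F|^2\le u_j+C\theta^j\le C\theta^j$. For $T$ large, also
\[
1-|F|^2\ge u_{j+2}-C\theta^je^{-T}\ge\bigl(\tfrac12\theta^2-Ce^{-T}\bigr)\theta^j\ge\tfrac14\theta^j.
\]
This is \eqref{eq:rate}.
\end{proof}

By \eqref{eq:rate}, $F$ is a proper holomorphic map into $\B^N$. It is injective, because $V_o^*F=t_o\psi_o$.

\subsection{Metric estimates}

We now fix $T$ and choose $\Gamma$.

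\begin{lemma}\label{lem:metric}
If $\Gamma$ is large in terms of $T$, then $F$ satisfies \eqref{eq:main}.
\end{lemma}

\begin{proof}
For $a\in\cN$, orthogonality gives
\[
V_a^*F=t_a\psi_a+H_a,\qquad H_a=\sum_{b\in\cN,\ K(a,b)>\Gamma}t_bV_a^*V_b\psi_b.
\]
For $b$ in this sum we have $t_b\le e^{-\eps h(z)+\eps K(b,z)}$. As $\eps\le\alpha/4$, we also have
\[
(\alpha-\eps)K(b,z)\ge\tfrac\alpha2|h(b)-h(z)|+\tfrac\eps2(\Gamma-K(a,z)).
\]
Summing with \eqref{eq:weights}, first within each level and then over the levels, we find
\begin{equation}\label{eq:tail}
|\dd H_a|_k(z)\le Ce^{-\eps\Gamma/2}e^{-\eps h(z)+\eps K(a,z)/2}.
\end{equation}

\emph{The differential.} Given $z$, choose $a\in\cN$ with $\sigma_a(z)\le1$ and $K(a,z)\le T+1$. By (L3), \eqref{eq:coeff} and \eqref{eq:tail},
\[
|\dd F_z(v)|\ge(c_T-C_Te^{-\eps\Gamma/2})e^{-\eps h(z)}k(z;v).
\]
For large $\Gamma$, \eqref{eq:ball} and \eqref{eq:rate} give $F^*k_{\B^N}\ge c_Tk$. The inequality $F^*k_{\B^N}\le k$ holds for every holomorphic map.

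\emph{The distance.} Let $q=(x\mid y)_o$, and let $\gamma$ be a geodesic from $x$ to $y$, parametrized as in \eqref{eq:geod}. We claim that
\begin{equation}\label{eq:kernel}
c_Te^{-2\eps q}\le|1-\langle F(x),F(y)\rangle|\le C_Te^{-2\eps q}.
\end{equation}
If $K(z,w)\le1$, then $K_{\B^N}(F(z),F(w))\le1$. So $|1-\langle F(z),F(w)\rangle|^{1/2}\le Ce^{-\eps h(z)}$ by \eqref{eq:ball} and \eqref{eq:rate}. Cut $\gamma$ at the integer parameters and add these estimates. By the triangle inequality and \eqref{eq:geod}, this proves the upper bound.

For the lower bound we use the identity
\[
2\Re(1-\langle F(x),F(y)\rangle)=(1-|F(x)|^2)+(1-|F(y)|^2)+|F(x)-F(y)|^2.
\]
Fix $R\ge2$ such that $|\psi_a|\le\sqrt\mu/2$ on $\{\sigma_a\ge R\}$. If $h(x)\le q+\Delta+R+T$, the first term on the right suffices, by \eqref{eq:rate}.

Otherwise choose $j$ with $0\le jT-(q+\Delta+R)<T$. Choose $a\in\cN_j$ within distance one of the point of $[o,x]$ where $h=jT$. Then $\sigma_a(x)\le1$, so $(a\mid x)_o>q+\Delta$. Hyperbolicity forces $(a\mid y)_o\le q+\Delta$, and so $\sigma_a(y)\ge R$. Therefore
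\[
t_a|\psi_a(x)-\psi_a(y)|\ge t_a\sqrt\mu/2\ge c_Te^{-\eps q}.
\]
On the other hand, $\gamma(0)$ is at bounded distance from the point of $[o,x]$ where $h=q$. Hence $K(a,\gamma(t))\le C_T+|t|$. By \eqref{eq:tail} and \eqref{eq:geod},
\[
|H_a(x)-H_a(y)|\le C_Te^{-\eps\Gamma/2}e^{-\eps q}\int_\R e^{-\eps|t|/2}\,\dd t.
\]
For large $\Gamma$ we conclude that $|F(x)-F(y)|\ge c_Te^{-\eps q}$. This proves \eqref{eq:kernel}.

By \eqref{eq:ball}, \eqref{eq:rate} and \eqref{eq:kernel}, $\cosh K_{\B^N}(F(x),F(y))$ is comparable to
\[
e^{\eps(h(x)+h(y)-2q)}=e^{\eps K(x,y)}.
\]
Taking logarithms completes the proof.
\end{proof}

\subsection{Curvature}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Lemmas~\ref{lem:induction} and~\ref{lem:metric} prove (b). Fix one such $F$, and let $g$ be the pullback of the K\"ahler metric of $\B^N$. Its norm is comparable to $k$, so $g$ is complete. By the Gauss equation for complex submanifolds, its bisectional curvature is at most $-2$.

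Given $a\in\Omega$, let $A$ be an automorphism of $\B^N$ with $A(F(a))=0$. The map $A\circ F\circ\Phi_a:\B^n\to\B^N$ sends $0$ to $0$ and induces the metric $\Phi_a^*g$. Its derivatives of each order at $0$ are bounded by Cauchy's estimates. Its differential at $0$ is bounded below, by (L1) and \eqref{eq:main}. Hence the curvature tensor of $g$ at $a$ is bounded independently of $a$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:convex} and~\ref{thm:C2}]
Theorem~\ref{thm:embed} and Proposition~\ref{prop:C2} give Theorem~\ref{thm:C2}. With Proposition~\ref{prop:convex}, Theorem~\ref{thm:embed} also shows that (a) implies (b) and (c). Since $\B^N$ is Gromov hyperbolic, (b) implies (a).

Assume (c), and let $D=\lim A_j\Omega\in\mathcal O(\Omega)$ and $w\in D$. If $D$ is not an affine limit, a subsequence of $A_j^{-1}w$ stays in a compact subset of $\Omega$. The metrics $k_{A_j\Omega}(w;\cdot)$ converge to $k_D(w;\cdot)$ \cite[Section~4]{BGZ}. So $A_j$ and $A_j^{-1}$ are bounded along this subsequence, and $D$ is an affine image of $\Omega$. In either case Theorem~\ref{thm:BGZ} applies to $D$, and Theorem~\ref{thm:Z} gives (a).

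For smooth boundaries, (a) is equivalent to finite type by \cite[Theorem~1.1]{Z16}.
\end{proof}

\section{Negative sectional curvature}\label{sec:sectional}

We use potentials $f(\rho)$, as Klembeck \cite{Klembeck} did near a strongly pseudoconvex boundary and Seshadri \cite{Seshadri} did on $\C^n$. The point is that a suitable $f$ makes all sectional curvatures negative wherever $\dd\rho\ne0$, whatever the shape of the level sets.

\subsection{A curvature identity}

For a K\"ahler metric $g$ with local potential $\phi$, put
\[
Q_g(v)=-R(v,\bar v,v,\bar v)=\phi_{vv\bar v\bar v}-|\phi_{vv\bar\bullet}|_g^2,
\]
where subscripts denote derivatives in holomorphic coordinates. Every real polynomial $Q$ of bidegree $(2,2)$ can be written as $Q(v)=\widetilde Q(v^2,v^2)$ for a unique Hermitian form $\widetilde Q$ on the symmetric square. Put
\[
\cK[Q](v,w)=\widetilde Q(vw,vw)-\Re\widetilde Q(v^2,w^2).
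\]
For a Hermitian form $\gamma\ge0$, let $\gamma(v)=\gamma(v,v)$ and $|v\wedge w|_\gamma^2=\gamma(v)\gamma(w)-(\Re\gamma(v,w))^2$. By the K\"ahler symmetries, the sectional curvature of $\Re g$ on the real plane spanned by $v,w$ is $-\cK[Q_g](v,w)/|v\wedge w|_g^2$. Polarization gives
\begin{equation}\label{eq:K1}
\cK[\gamma^2](v,w)=\tfrac12|v\wedge w|_\gamma^2+\tfrac32(\Im\gamma(v,w))^2.
\end{equation}
For $\gamma>0$, the quotient $\cK[Q](v,w)/|v\wedge w|^2_\gamma$ depends only on the real plane. So there is $C_0$, depending only on the dimension, such that
\begin{equation}\label{eq:K2}
|Q|\le\gamma^2\quad\Longrightarrow\quad|\cK[Q](v,w)|\le C_0|v\wedge w|_\gamma^2.
\end{equation}

Let $\rho$ be smooth and strictly plurisubharmonic, and let $L$ be the K\"ahler metric with potential $\rho$. Put $a=\partial\rho$ and $A=|a|_L^2$, and let $q$ be the $(2,0)$ part of the $L$-Hessian of $\rho$. For a function $f$ with $f',f''>0$, let
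\[
p=f''/f',\qquad\kappa=p'/p.
\]
The metric with potential $f(\rho)$ is $g=f'\,(L+p|a|^2)$. Below we abbreviate $L(v)$, $a(v)$ and $q(v,v)$ to $L$, $a$ and $q$.

\begin{lemma}\label{lem:identity}
We have
\[
\frac{Q_g}{f''}=2(L+\kappa|a|^2)^2+(p\kappa+\kappa'-2\kappa^2)|a|^4+\frac{Q_L}p+\frac{|q-(p-\kappa)a^2|^2}{1+pA}.
\]
\end{lemma}

\begin{proof}
In normal coordinates for $L$, the third derivatives of $\rho$ of type $(2,1)$ vanish at the center. There $q=\rho_{vv}$ and $Q_L=\rho_{vv\bar v\bar v}$. For $\phi=f(\rho)$ and $b=f'''a^2+f''q$, the chain rule gives
\begin{align*}
\phi_{vv\bar w}&=b\,\overline{a(w)}+2f''aL(v,w),\\
\phi_{vv\bar v\bar v}&=\Bigl(f''''-\frac{(f''')^2}{f''}\Bigr)|a|^4+4f'''|a|^2L+2f''L^2+f'Q_L+\frac{|b|^2}{f''}.
\end{align*}
Put $W=f'+f''A$. Inverting the rank-one perturbation $g=f'L+f''|a|^2$ yields
\[
|\phi_{vv\bar\bullet}|_g^2=\frac{4(f'')^2}{f'}|a|^2L+\frac AW|b|^2+\frac{4f''}W\Re(b\bar a^2)-\frac{4(f'')^3}{f'W}|a|^4 .
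\]
Subtract, and use $1/f''-A/W=f'/(f''W)$:
\begin{align*}
Q_g={}&2f''L^2+4\Bigl(f'''-\frac{(f'')^2}{f'}\Bigr)|a|^2L+\Bigl(f''''-\frac{(f''')^2}{f''}\Bigr)|a|^4\\
&+f'Q_L+\frac{f'}{f''W}\Bigl|b-\frac{2(f'')^2}{f'}a^2\Bigr|^2 .
\end{align*}
It remains to insert $f'''/f''=p+\kappa$ and $(f'''/f'')'=p\kappa+\kappa'$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $Y$ be compact, and suppose that $q=0$ near the critical points of $\rho$ in $Y$. There is $\lambda>0$, independent of $f$, with the following property. At every point of $Y$ where
\begin{equation}\label{eq:ode}
\lambda\le\kappa\le p,\qquad p\kappa+\kappa'\ge2\kappa^2,
\end{equation}
all sectional curvatures of $g$ are at most $-\kappa^2/(2pf')$.
\end{lemma}

\begin{proof}
Put $\gamma=L+\kappa|a|^2$. By Lemma~\ref{lem:identity}, $Q_g/f''$ is the sum of $2\gamma^2$, a nonnegative multiple of $|a|^4$, and
\[
E=\frac{Q_L}p+\frac{|q|^2-2(p-\kappa)\Re(q\bar a^2)}{1+pA}.
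\]
We have $|a|^2\le A\gamma/(1+\kappa A)$. With norms taken with respect to $L$, it follows that
\[
|E|\le\Bigl(\frac{\|Q_L\|}\kappa+\frac{\|q\|^2+2\|q\|}{1+\kappa A}\Bigr)\gamma^2 .
\]
On $Y\cap\operatorname{supp}q$ the function $A$ has a positive lower bound. So $|E|\le\gamma^2/(2C_0)$ if $\lambda$ is large. By \eqref{eq:K1}, $\cK[|a|^4]\ge0$. Thus \eqref{eq:K1} and \eqref{eq:K2} give $\cK[Q_g]\ge\frac12f''|v\wedge w|_\gamma^2$. The lemma follows, since $g\le(f'p/\kappa)\gamma$.
\end{proof}

The hypothesis on $q$ can be arranged in Theorems~\ref{thm:pinched} and~\ref{thm:hadamard}. On a small coordinate ball centered at the minimum, $\rho$ has positive radial derivative away from the center. On that ball, replace $\rho$ by a regularized maximum of $\rho$ and $\min\rho+\eta(1+|z|^2)$, with $\eta>0$ small. The new function is strictly plurisubharmonic, has positive radial derivative, and agrees with $\rho$ near the boundary of the ball. Near the center it is $\eta|z|^2$ plus a constant, so $q=0$ there. We assume from now on that this change has been made.

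\subsection{Choice of the potential}

\begin{proof}[Proof of Theorem~\ref{thm:pinched}]
Let $\lambda$ be given by Lemma~\ref{lem:criterion} for $Y=\overline\Omega$. Write $u=-\rho$, with values in $(0,u_0]$ on $\Omega$. For $0<\eta\le1/(4\lambda)$, put
\[
\chi(y)=\frac\eta{\eta+y}+\lambda y,
\]
and solve $\dd y/\dd u=\chi(y)$ with $y(0)=0$. The integral $\int_0^{1/(4\lambda)}\dd y/\chi(y)$ tends to infinity as $\eta\to0$. So we can fix $\eta$ with $y\le1/(4\lambda)$ on $[0,u_0]$. In particular $1/(\eta+y)\ge2\lambda$, and hence $\chi(y)\le1$.

Define $f$ by $p(t)=1/y(-t)$ and $f'=\exp\int p$. Then $\kappa=\chi(y)/y\in[\lambda,p]$, and
\[
p\kappa+\kappa'-2\kappa^2=\frac\chi{y^2}\,\frac{\dd}{\dd y}\bigl(y(1-\chi)\bigr)
=\frac\chi y\Bigl(\frac{2\eta+y}{(\eta+y)^2}-2\lambda\Bigr)\ge0 .
\]
So \eqref{eq:ode} holds throughout $\Omega$. Since $y=u+O(u^2)$, we have $p=1/u+O(1)$. Therefore $p\asymp\kappa\asymp f'\asymp1/u$ and $|\kappa'|\le C/u^2$.

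Lemma~\ref{lem:criterion} now bounds the sectional curvature above by a negative constant. Lemma~\ref{lem:identity} gives $|Q_g|\le Cf''(L+p|a|^2)^2\le Cg^2$, so the curvature is bounded below by \eqref{eq:K2}. Finally, $g\ge c|\partial\log u|^2$, so $g$ is complete.

Now let $\Omega\ni0$ be smoothly bounded, convex and of type two, hence strongly pseudoconvex. Let $\mu$ be its Minkowski gauge. For large $l$, the function $\mu^l$ is strictly plurisubharmonic along $\partial\Omega$, and by homogeneity on $\C^n\setminus\{0\}$. A regularized maximum of $\mu^l-1$ and $\eta(1+|z|^2)-1$, with $\eta$ small, has positive radial derivative away from $0$. It is a defining function of the required kind.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hadamard}]
Clearly (iii) implies (i). Under (i), the squared distance from a point is a smooth exhaustion with positive definite Hessian. As the metric is K\"ahler, this function is strictly plurisubharmonic, and (ii) follows.

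Assume (ii), with $\min\rho=0$. Let $\lambda(t)$ be a nondecreasing choice of the constants of Lemma~\ref{lem:criterion} for the sets $\{\rho\le t\}$. Choose a smooth $\omega:[0,\infty)\to(0,1]$ with $\int_t^\infty\omega\le1/\lambda(t)$, and define
\[
\kappa(t)=\Bigl(\int_t^\infty\omega\Bigr)^{-1},\qquad
p(t)=2\kappa(0)\exp\int_0^t\kappa,\qquad
f'(t)=\exp\int_0^tp .
\]
Then $0<\kappa'\le\kappa^2$. So $p/\kappa$ is nondecreasing, and $p\ge2\kappa$. Thus \eqref{eq:ode} holds at every point, and $g$ has negative sectional curvature. Since $g\ge f''(0)|\partial\rho|^2$ and $\rho$ is proper, $g$ is complete.
\end{proof}

\section{Applications}\label{sec:appl}

The kernel $P(z,w)=\langle F(z),F(w)\rangle$ gives a global formula for the Kobayashi distance, of the same shape as those in \cite{BB,LQWZ}. It needs no smoothness in the convex case, although its error term, unlike that of \cite{LQWZ}, depends on the domain. The same kernel gives peak functions.

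\begin{corollary}
Let $\Omega$ be a Gromov hyperbolic bounded convex domain, or a smoothly bounded pseudoconvex domain of finite type in $\C^2$. For the map $F$ of Section~\ref{sec:embedding},
\[
K_\Omega(x,y)=\frac1\eps\log\frac{|1-P(x,y)|}{\sqrt{(1-P(x,x))(1-P(y,y))}}+O(1),\qquad x,y\in\Omega .
\]
Moreover, $P$ extends H\"older continuously to $\overline\Omega\times\overline\Omega$, and $\frac12(1+P(\cdot,\xi))$ is a holomorphic peak function at each $\xi\in\partial\Omega$.
\end{corollary}

\begin{proof}
The formula follows from \eqref{eq:main} and \eqref{eq:ball}. Summing \eqref{eq:G} gives $|\dd F|_k\le Ce^{-\eps h}$. By \eqref{eq:c2} or \eqref{eq:f1}, this is at most $C\delta^c$. So the Euclidean gradient of $F$ is $O(\delta^{c-1})$. By the Hardy--Littlewood lemma, $F$ is H\"older continuous on the closure of the Lipschitz domain $\Omega$. The extension maps $\partial\Omega$ into the unit sphere. It is injective, because in both constructions $\psi_o$ is injective on $\overline\Omega$. Hence $|1+P(z,\xi)|=2$ only for $z=\xi$.
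\end{proof}

\end{document}
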